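\documentclass[leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\real}{{\mathbb R}}
\newcommand{\ent}{{\mathbb Z}}
\newcommand{\com}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\LG}{{\mathcal L}_\omega(G)}
\newcommand{\A}{{\mathcal A}}
\newcommand{\Hol}{{\mathcal C}}
\newcommand{\D}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\spec}{\operatorname{sp}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Radial Fourier multipliers on free and hyperbolic groups}
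\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a H\"ormander-Mikhlin theorem for functions of the word length on free groups, and more generally on all hyperbolic groups. A symbol with more than $3/2$ derivatives in $L_2$, uniformly over the dyadic scales, is a completely bounded multiplier on the noncommutative $L_p$-spaces of the group for all $1<p<\infty$. For a given $p$, H\"older regularity of any order $s>3|1/p-1/2|$ suffices, and this threshold is optimal on free groups. We also obtain the Littlewood-Paley decomposition associated with the word length. The results hold for twisted group algebras too. The proofs rest on transference to operator-valued trigonometric polynomials and use no Markov semigroup, so they cover hyperbolic groups with property (T).
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is concerned with Fourier multipliers on the noncommutative $L_p$-spaces of a discrete group. For $\ent^d$ the subject is classical, and Chen, Xu and Yin \cite{CXY} showed that its completely bounded part is unchanged when the torus is deformed into a quantum torus. Much less is known for non-amenable groups. Already for free groups, the basic symbols are the radial ones, and the classical smoothness criterion has no counterpart for them so far.

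Let us describe the problem. Let $G$ be a finitely generated group with word length $\ell$, and let $\mathcal L(G)$ be the von Neumann algebra generated by its left regular representation $\lambda$. A function $m$ on $[0,\infty)$ defines the radial multiplier
 $$m(\ell):\ \sum_g\hat x(g)\lambda(g)\ \longmapsto\ \sum_g m(\ell(g))\,\hat x(g)\lambda(g).$$
One asks whether a scale invariant bound on finitely many derivatives of $m$ makes $m(\ell)$ bounded on $L_p(\mathcal L(G))$ for $1<p<\infty$. For free groups, the lack of such a theorem is pointed out in the recent work of Gonz\'alez-P\'erez, Lyu, Parcet, P\'erez-Garc\'ia, Wang and Zhao \cite[Introduction]{GLPPWZ}.

The closest results are the following. Junge, Le Merdy and Xu \cite{JLX} established an $H_\infty$-functional calculus for the word length of a free group, which applies to symbols that are bounded and holomorphic on a sector. The spectral theorem of \cite{GJP} assumes doubling and Gaussian bounds. The theorems of \cite{JMP14, JMP18} are formulated in terms of cocycles, and the cocycle of the free word length is infinite dimensional. Those of \cite{MR, MRX} concern symbols that depend on the beginning of a reduced word. For symbols living on a single dyadic scale, bounds on $L_\infty$ are available on all hyperbolic groups by the work of Ozawa \cite{Oz} and of Mei and de la Salle \cite{MS}. What is missing is a way to add up the scales. One cannot do this on Schatten classes and transfer back: the Fourier-Schur transference of \cite{NR, CXY} fails on the $L_p$-spaces of free groups, even for radial symbols \cite{GPPW}.

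\medskip

We solve the problem for every hyperbolic group. Our results are of three kinds.
\begin{enumerate}[{\rm i)}]
\item {\it Fourier multipliers.} Let $\psi$ be the usual dyadic bump function. If
 $$\sup_{j\ge0}\|\psi\, m(2^j\cdot)\|_{H^s(\real)}<\infty\quad\text{for some } s>3/2,$$
then $m(\ell)$ is completely bounded on $L_p(\mathcal L(G))$ for all $1<p<\infty$. In particular, the Mikhlin condition on two derivatives suffices. For a given $p$, it is enough that $m\circ\exp$ be H\"older of order $s>3|1/p-1/2|$ (Theorem~\ref{th:main}). On free groups the constants do not depend on the number of generators.

\item {\it Littlewood-Paley theory.} The $L_p$-norm of $x$ is equivalent to that of the square function of its smooth dyadic blocks (Corollary~\ref{cor:LP}). To our knowledge this is the first such decomposition for hyperbolic groups with property (T), where no unbounded conditionally negative length exists.

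\item {\it Optimality.} On the free groups $\F_\nu$, $2\le\nu<\infty$, neither of the indices $3/2$ and $3|1/p-1/2|$ can be lowered (Theorem~\ref{th:sharp}).
\end{enumerate}
Statements i) and ii) are special cases of a theorem for twisted algebras of groups with a length function. Its only assumption is a polynomial bound on the Schur multipliers $e^{-z\ell}$. With other indices, it applies to Coxeter groups and to products of hyperbolic groups.

Two of our estimates parallel the transference method of \cite{CXY}, where an element of a quantum torus is represented both as a twisted Toeplitz matrix and as an operator-valued function on the usual torus. Each representation survives on a general group at one endpoint. The first gives bounds on $L_\infty$. For the second, we replace the dual action by conjugation with $e^{{\rm i}\xi\ell}$ on $L_2$. This turns multiplication by an element of degree $R$ into an operator-valued trigonometric polynomial of degree $R$. Interpolating, we find that a multiplier at a large scale almost commutes with elements of small degree. We apply this to integer powers of the partial sums of a square function. These weights are positive and have controlled degree, so they can play the role of the adapted weights of martingale theory. The argument is modelled in part on the noncommutative martingale inequalities of Pisier and Xu \cite{PX97} and on Bony's paraproducts. On $\real^d$, the principle that estimates on single scales and a little regularity imply a global $L_p$ bound is due to Carbery \cite{Ca} and Seeger \cite{Se}.

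\medskip

The paper is organized as follows. Section~\ref{sec:pre} fixes the notation and contains the two transference estimates. In Section~\ref{sec:vec} we prove a vector-valued inequality for multipliers on dyadic scales. It is used in Section~\ref{sec:square} to bound the Littlewood-Paley square function. The multiplier theorem is deduced in Section~\ref{sec:mult}, and its optimality is shown in Section~\ref{sec:sharp}.

\section{Preliminaries}\label{sec:pre}

\subsection{Noncommutative $L_p$ spaces}

Let $\M$ be a von Neumann algebra with a normal faithful finite trace $\tau$. We refer to \cite{PX03} for the spaces $L_p(\M)$, and write $\la x,y\ra=\tau(xy^*)$. For a finite sequence $x=(x_j)$ in $L_p(\M)$, $1\le p\le\infty$, let
 $$\|x\|_{C_p}=\Big\|\Big(\sum_jx_j^*x_j\Big)^{1/2}\Big\|_p,\qquad
 \|x\|_{R_p}=\Big\|\Big(\sum_jx_jx_j^*\Big)^{1/2}\Big\|_p .$$
These are the norms in $L_p(\mathcal B(\ell_2)\overline\otimes\M)$ of the column and the row with entries $x_j$. Both families form complex interpolation scales. H\"older's inequality gives
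 \begin{equation}\label{eq:holder}
 \Big|\sum_j\la x_j,y_j\ra\Big|\le\|x\|_{R_p}\|y\|_{R_{p'}},
 \end{equation}
and interpolation between $p=2$ and $p=\infty$ gives
 \begin{equation}\label{eq:diag}
 \Big(\sum_j\|x_j\|_p^p\Big)^{1/p}\le\min\big\{\|x\|_{C_p},\,\|x\|_{R_p}\big\},\qquad 2\le p<\infty .
 \end{equation}

We will use three known results. First, the triangular projection is bounded on $L_p(\mathcal B(\ell_2)\overline\otimes\M)$ for $1<p<\infty$, with a bound depending only on $p$ (see \cite[Section~8]{PX03}). Second, the completely bounded norm of a map $T$ on $L_p(\M)$ is the supremum over $n$ of the norms of ${\rm id}\otimes T$ on $L_p(\mathbb M_n\otimes\M)$ \cite{Pi98}. The third is Pisier's inequality for $p$-orthogonal sums \cite{Pi00}.

\begin{thm}[Pisier]\label{th:pisier}
Let $p>2$ be an even integer. Let $y=(y_j)$ be a finite sequence in $L_p(\M)$ such that $\tau(y_{j_1}^*y_{j_2}\cdots y_{j_{p-1}}^*y_{j_p})=0$ whenever $j_1,\dots,j_p$ are distinct. Then
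 $$\Big\|\sum_jy_j\Big\|_p\le C\,p\,\max\big\{\|y\|_{C_p},\,\|y\|_{R_p}\big\},$$
where $C$ is an absolute constant.
\end{thm}

\subsection{Twisted group algebras}

Let $G$ be a discrete group. A length function is a map $\ell:G\to\ent_+=\{0,1,2,\dots\}$ with $\ell(e)=0$, $\ell(g^{-1})=\ell(g)$ and $\ell(gh)\le\ell(g)+\ell(h)$. Let $\omega$ be a normalized $2$-cocycle on $G$ with values in the unit circle. The unitaries $U^g\delta_h=\omega(g,h)\delta_{gh}$ on $\ell_2(G)$ generate the von Neumann algebra $\LG$, whose trace is $x\mapsto\la x\delta_e,\delta_e\ra$. For $\omega=1$ this is $\mathcal L(G)$, and for $G=\ent^d$ one gets the quantum tori.

From now on $\M=\mathbb M_n\otimes\LG$, with the product trace $\tau$. No constant will depend on $n$ or $\omega$, so all our bounds are complete bounds. A polynomial is a finite sum $x=\sum_g\hat x(g)\otimes U^g$ with $\hat x(g)\in\mathbb M_n$. We have
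 $$L_2(\M)=\bigoplus_{k\ge0}H_k,\qquad H_k=\overline{\rm span}\,\{c\otimes U^g:\ c\in\mathbb M_n,\ \ell(g)=k\}.$$
Let $\spec(x)$ be the set of those $k$ for which $x$ has a nonzero component in $H_k$, and let $\deg x=\sup\spec(x)$. Then $\spec(x^*)=\spec(x)$. By the triangle inequality for $\ell$, if $a\in\M$ and $\deg a\le R$, then
 \begin{equation}\label{eq:band}
 H_k\,a\subset\bigoplus_{|l-k|\le R}H_l .
 \end{equation}
In particular, $\deg(xy)\le\deg x+\deg y$ for $x,y\in\M$.

For a function $m$ defined on $\ent_+$, the multiplier $m(\ell)$ acts on $H_k$ as the scalar $m(k)$. On polynomials it satisfies
 \begin{equation}\label{eq:sym}
 (m(\ell)x)^*=\bar m(\ell)(x^*),\qquad \tau\big((m(\ell)x)\,y\big)=\tau\big(x\,(m(\ell)y)\big).
 \end{equation}
So it has the same norm on $L_p(\M)$ and on $L_{p'}(\M)$.

We fix an even smooth function $\f$ which is nonincreasing on $[0,\infty)$, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Let $\psi(t)=\f(t)-\f(2t)$ for $t\ge0$ and $\psi(t)=0$ for $t<0$. For $j\in\ent$ put
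 $$\Phi_j=\f(2^{-j}\ell),\qquad \D_j=\Phi_j-\Phi_{j-1}=\psi(2^{-j}\ell),\qquad
 \D_j^\sharp=\sum_{|i-j|\le2}\D_i .$$
Then $\Phi_{-1}$ is the projection onto $H_0$, $\D_j=0$ for $j<0$, and $\Phi_{-1}+\sum_{j\ge0}\D_j={\rm id}$. The symbol of $\D_j$ takes its values in $[0,1]$ and is supported in $[2^{j-1},2^{j+1}]$. That of $\D_j^\sharp$ equals $1$ on $[2^{j-2},2^{j+2}]$.

\subsection{Transference}

As in \cite[Section~7]{CXY}, an element $x\in\M$ is represented on $\com^n\otimes\ell_2(G)$ by the twisted Toeplitz matrix
 $$[x]=\big(\omega(gh^{-1},h)\,\hat x(gh^{-1})\big)_{g,h\in G}.$$
The matrix of $m(\ell)x$ is the Schur product of $[x]$ with the kernel $m(\ell(gh^{-1}))$. Let $\|m(\ell)\|_S$ be the norm of this kernel as a Schur multiplier on $\mathcal B(\ell_2(G))$. Bounded Schur multipliers are normal and completely bounded with the same norm. Hence, by \eqref{eq:sym} and interpolation,
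 \begin{equation}\label{eq:schur}
 \|m(\ell)x\|_p\le\|m(\ell)\|_S\,\|x\|_p,\qquad 1\le p\le\infty .
 \end{equation}

\begin{defi}\label{df:order}
Let $\sigma>0$. We say that $(G,\ell)$ is of order $\sigma$, with constant $K$, if
 $$\|e^{-z\ell}\|_S\le K\Big(\frac{|z|}{\re z}\Big)^{\sigma},\qquad \re z>0 .$$
\end{defi}

The next proposition collects known facts.

\begin{prop}\label{prop:examples}
\begin{enumerate}[{\rm i)}]
\item Let $G$ act on a tree, let $o$ be a vertex and $\ell(g)=d(o,go)$. Then $(G,\ell)$ is of order $1$ with $K=1$. This applies to the word length of any free group.
\item A hyperbolic group, with the word length of any finite generating set, is of order $1$.
\item A direct product of $\nu$ hyperbolic groups, with the sum of their word lengths, is of order $\nu$. A finitely generated Coxeter group with its standard word length is of finite order.
\end{enumerate}
\end{prop}

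\begin{proof}
Writing $1-e^{-z}=\int_0^1ze^{-zu}du$, we see that
 \begin{equation}\label{eq:exp}
 |1-e^{-z}|\le\frac{|z|}{\re z}\,\big(1-e^{-\re z}\big).
 \end{equation}

i) We recall the argument of \cite{PS, HSS}. Attach a ray to the tree and let $v=v_0,v_1,\dots$ be the geodesic from a vertex $v$ to the end of this ray. For $|\zeta|<1$,
 $$\zeta^{d(v,w)}=(1-\zeta^2)\Big\la\sum_{i\ge0}\zeta^i\delta_{v_i},\ \sum_{i\ge0}\bar\zeta^{\,i}\delta_{w_i}\Big\ra .$$
So this kernel has Schur norm at most $|1-\zeta^2|/(1-|\zeta|^2)$. Since $\ell(gh^{-1})=d(g^{-1}o,h^{-1}o)$, it remains to take $\zeta=e^{-z}$ and to use \eqref{eq:exp} with $2z$.

ii) By \cite[Theorem~1]{Oz}, on a hyperbolic graph of bounded degree the kernel $\zeta^{d(v,w)}$ has Schur norm at most $C|1-\zeta|/(1-|\zeta|)$ for all $|\zeta|<1$, where $C$ depends only on the graph. Apply this to the Cayley graph and use \eqref{eq:exp}.

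iii) The Schur norm is submultiplicative. For the second assertion, use that a finitely generated Coxeter group embeds isometrically into a finite product of trees with the $\ell_1$-metric \cite{DJ}.
\end{proof}

In Sections~\ref{sec:pre}--\ref{sec:mult}, $(G,\ell)$ is of order $\sigma$ with constant $K$. The constants implicit in $\lesssim$ depend only on $\sigma$, $K$, $\f$ and the exponents involved.

Let $\A_\sigma$ be the Banach algebra of the functions $f(t)=\int_\real\hat f(\xi)e^{{\rm i}\xi t}d\xi$ such that
 $$\|f\|_{\A_\sigma}=\int_\real|\hat f(\xi)|\,(1+|\xi|)^\sigma d\xi<\infty .$$
By the Cauchy-Schwarz inequality it contains the Sobolev spaces $H^s(\real)$ for $s>\sigma+1/2$, and also the Besov space $B_{2,1}^{\sigma+1/2}(\real)$. We call $f$ {\it admissible} if it is supported in $[-2,2]$ and $\|f\|_{\A_\sigma}\le1$. Note that $\f$ and $\psi$ are constant multiples of admissible functions.

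\begin{lem}\label{lem:local}
If $f$ is admissible and $R>0$, then $\|f(\ell/R)x\|_p\lesssim\|x\|_p$ for $1\le p\le\infty$. Moreover,
 \begin{equation}\label{eq:lp}
 \Big(\sum_j\|\D_jx\|_p^p\Big)^{1/p}\lesssim\|x\|_p,\qquad 2\le p<\infty .
 \end{equation}
\end{lem}

\begin{proof}
Let $F(t)=f(t)\,\f(t/2)e^t$. Then $\|F\|_{\A_\sigma}\lesssim1$ and
 $$f(\ell/R)=\int_\real\hat F(\xi)\,e^{-(1-{\rm i}\xi)\ell/R}\,d\xi .$$
Thus $\|f(\ell/R)\|_S\le K\|F\|_{\A_\sigma}$, and \eqref{eq:schur} gives the first assertion. In particular $\sup_j\|\D_jx\|_\infty\lesssim\|x\|_\infty$. Since also $\sum_j\|\D_jx\|_2^2\le\|x\|_2^2$, we get \eqref{eq:lp} by interpolation.
\end{proof}

We turn to the second form of transference. On a quantum torus, the map $a\mapsto\tilde a$ of \cite{CXY} is given by the dual action. No such action is available here, but there is a substitute on $L_2(\M)$. Let $V_\xi=e^{{\rm i}\xi\ell}$, a unitary operator on $L_2(\M)$, and let $\rho(a)$ be the right multiplication by $a\in\M$. Set
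 $$\tilde a(\xi)=V_\xi\,\rho(a)\,V_\xi^*,\qquad \xi\in\real/2\pi\ent .$$
(Commutators with a length function go back to Connes \cite{Co}.)

\begin{lem}\label{lem:comm}
Let $2\le p<\infty$ and $1/p+1/r=1/2$. There is $\delta=\delta(p,\sigma)>0$ with the following property. If $f$ is admissible, $T=f(2^{-j}\ell)$ and $a\in\M$ has degree at most $R$, where $R>0$, then
 $$\|T(xa)-T(x)a\|_2\lesssim(2^{-j}R)^\delta\,\|x\|_p\,\|a\|_r,\qquad x\in L_p(\M).$$
\end{lem}

\begin{proof}
Let $\eta=\min\{\sigma,1\}$, and consider first $p=2$. By \eqref{eq:band}, $\tilde a$ is a trigonometric polynomial of degree at most $R$ with values in $\mathcal B(L_2(\M))$. Its norm at every point is $\|a\|_\infty$. Bernstein's inequality, applied to the functions $\la\tilde a(\cdot)u,v\ra$, yields
 $$\|\tilde a(\xi)-\tilde a(0)\|\le\min\{2,R|\xi|\}\,\|a\|_\infty\le2(R|\xi|)^\eta\|a\|_\infty .$$
On the other hand,
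 $$T\rho(a)-\rho(a)T=\int_\real\hat f(\xi)\,\big(\tilde a(2^{-j}\xi)-\tilde a(0)\big)V_{2^{-j}\xi}\,d\xi .$$
So this commutator has norm at most $2(2^{-j}R)^\eta\|a\|_\infty$.

For general $p$, let $\Phi=\f(\ell/R)$ and define, for arbitrary $x$ and $b$,
 $$B(x,b)=T\big(x\,\Phi b\big)-T(x)\,\Phi b .$$
We have $\deg\Phi b\le2R$. By the case $p=2$ and Lemma~\ref{lem:local}, $B$ maps $L_2\times L_\infty$ into $L_2$ with norm $\lesssim(2^{-j}R)^\eta$. By Lemma~\ref{lem:local} alone, it maps $L_\infty\times L_2$ into $L_2$ with norm $\lesssim1$. Bilinear complex interpolation shows that it maps $L_p\times L_r$ into $L_2$ with norm $\lesssim(2^{-j}R)^{2\eta/p}$. Since $\Phi a=a$, the lemma follows with $\delta=2\eta/p$.
\end{proof}

\section{Vector-valued inequalities}\label{sec:vec}

The purpose of this section is to prove the following analogue of Stein's inequality for conditional expectations (cf. \cite{PX97}). The maps involved need not be positive.

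\begin{thm}\label{th:vec}
Let $2\le p<\infty$. Let $(f_j)_{j\ge0}$ be admissible functions and $T_j=f_j(2^{-j}\ell)$. Then for every finite sequence $x=(x_j)$ in $L_p(\M)$,
 $$\|(T_jx_j)\|_{C_p}\lesssim\|x\|_{C_p}\quad\text{and}\quad\|(T_jx_j)\|_{R_p}\lesssim\|x\|_{R_p}.$$
\end{thm}

We first introduce the weights used here and in the next section. Let $\alpha\ge1$ be an integer and
 \begin{equation}\label{eq:exponents}
 p=4\alpha+2,\qquad r=\frac p{2\alpha},\qquad\text{so that}\quad\frac1p+\frac1r=\frac12 .
 \end{equation}
For an integer $1\le k\le p$, we abbreviate the row norm $\|\cdot\|_{R_{p/k}}$ to $\|\cdot\|_{[k]}$. Thus $\|\cdot\|_{[2\alpha+1]}$ is the norm of $\ell_2(L_2(\M))$, and $\|\cdot\|_{[k]}$ is in duality with $\|\cdot\|_{[p-k]}$ as in \eqref{eq:holder}.

Let $y_0,\dots,y_N\in\M$, and let $y_j=0$ for all other $j\in\ent$. Define
 \begin{equation}\label{eq:weights}
 \La=\|y\|_{C_p},\qquad\Si_j=\sum_{i\le j}y_i^*y_i,\qquad a_j=\Si_j^\alpha,\qquad b_j=a_j-a_{j-1}.
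 \end{equation}
Expanding the difference of two powers, we have
 \begin{equation}\label{eq:b}
 b_j=\sum_{i=0}^{\alpha-1}\beta_{i,j}\,\gamma_{i,j}^*,\qquad\text{where}\quad
 \beta_{i,j}=\Si_j^{\,i}\,y_j^*,\quad\gamma_{i,j}=\Si_{j-1}^{\,\alpha-1-i}\,y_j^* .
 \end{equation}
If $\deg y_j\le2^{j+1}$ for all $j$, then
 \begin{equation}\label{eq:deg}
 a_j,\ b_j,\ \beta_{i,j}\ \text{and}\ \gamma_{i,j}\ \text{have degree at most }\alpha2^{j+2}.
 \end{equation}

\begin{lem}\label{lem:weights}
With the above notation, the following hold for every $\kappa\in\ent$ and every finite sequence $z=(z_j)$ in $\M$.
\begin{enumerate}[{\rm i)}]
\item $\|(\Si_{j-\kappa}z_j)\|_{[k+2]}\lesssim\La^2\|z\|_{[k]}$ for $1\le k\le p-2$.
\item $\big(\sum_j\|z_ja_{j-\kappa}\|_2^2\big)^{1/2}\lesssim\La^{2\alpha}\|z\|_{C_p}$.
\item $\|(\beta_{i,j})_j\|_{[2i+1]}\lesssim\La^{2i+1}$ and $\|(\gamma_{i,j})_j\|_{[2\alpha-1-2i]}\lesssim\La^{2\alpha-1-2i}$ for $0\le i<\alpha$.
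\item $\big(\sum_j\|b_j\|_r^r\big)^{1/r}\lesssim\La^{2\alpha}$.
\item $\La^p\lesssim\sum_j\|y_ja_j\|_2^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y$ be the column $(y_i)$ and $Z$ the row $(z_j)$. The matrix $YZ=(y_iz_j)_{i,j}$ has norm at most $\La\|z\|_{[k]}$ in $L_{p/(k+1)}$. Let $W$ be obtained from it by keeping only the entries with $i\le j-\kappa$. Since $1<p/(k+1)<\infty$, the boundedness of the triangular projection gives $\|W\|_{p/(k+1)}\lesssim\La\|z\|_{[k]}$. The row $(\Si_{j-\kappa}z_j)$ equals $Y^*W$, so i) follows from H\"older's inequality.

The left hand side of ii) is $\|(\Si_{j-\kappa}^\alpha z_j^*)\|_{[2\alpha+1]}$, and $\|(z_j^*)\|_{[1]}=\|z\|_{C_p}$. So ii) follows from $\alpha$ applications of i). We get iii) in the same way, starting from $\|(y_j^*)\|_{[1]}=\La$.

The exponents $p/(2i+1)$ and $p/(2\alpha-1-2i)$ are greater than $2$, and their reciprocals add up to $1/r$. Thus iv) follows from \eqref{eq:b}, iii), \eqref{eq:diag} and H\"older's inequality.

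Finally, let $q=p/2=2\alpha+1$. For positive $A,B\in\M$, the inequalities of H\"older and Young give $q\,\tau(A^{q-1}B)\le(q-1)\tau(A^q)+\tau(B^q)$, that is,
 $$\tau(A^q)-\tau(B^q)\le q\,\tau\big(A^{q-1}(A-B)\big).$$
For $A=\Si_j$ and $B=\Si_{j-1}$ the right hand side is $q\|y_ja_j\|_2^2$. Summing over $j$ and using $\tau(\Si_N^q)=\La^p$, we obtain v).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:vec}]
The row inequality follows from the column one by \eqref{eq:sym}, since $\bar f_j$ is admissible. The case $p=2$ is clear because $|f_j|\le1$. By interpolation and density, we may therefore assume that $p$ is as in \eqref{eq:exponents} and that the $x_j$ are polynomials.

Let $y_j=T_jx_j$, so that $\deg y_j\le2^{j+1}$, and use the notation \eqref{eq:weights}. Since $a_j=\sum_{k=0}^jb_k$,
 $$y_ja_j=T_j(x_ja_j)+\sum_{k=0}^j\big(T_j(x_j)b_k-T_j(x_jb_k)\big).$$
By \eqref{eq:deg} and Lemma~\ref{lem:comm},
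 $$\|y_ja_j\|_2\lesssim\|x_ja_j\|_2+\|x_j\|_p\sum_{k=0}^j2^{-\delta(j-k)}\|b_k\|_r .$$
We take the $\ell_2$-norm in $j$. For the first term we use Lemma~\ref{lem:weights}~ii). For the second we use H\"older's inequality, Young's convolution inequality in $\ell_r$, \eqref{eq:diag} and Lemma~\ref{lem:weights}~iv). Both terms contribute $\lesssim\La^{2\alpha}\|x\|_{C_p}$. Then Lemma~\ref{lem:weights}~v) gives
 $$\La^{4\alpha+2}\lesssim\La^{4\alpha}\|x\|_{C_p}^2 .$$
As $\La$ is finite, $\La\lesssim\|x\|_{C_p}$.
\end{proof}

\section{The square function}\label{sec:square}

The following estimate is the main step toward the multiplier theorem.

\begin{thm}\label{th:square}
Let $2\le p<\infty$. Then for every polynomial $x$,
 $$\max\big\{\|(\D_jx)\|_{C_p},\ \|(\D_jx)\|_{R_p}\big\}\lesssim\|x\|_p .$$
\end{thm}

For free groups, inequalities of this kind for the Poisson semigroup are proved in \cite{JLX} by means of a dilation. Here we use the weights of Section~\ref{sec:vec} again. They reduce the problem to one in $L_2$, which is handled by a summation by parts.

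\begin{proof}
As before, it suffices to treat the column norm for $p$ as in \eqref{eq:exponents}. Choose $N\ge0$ with $\deg x\le2^N$ and let $y_j=\D_jx$. Then $y_j=0$ unless $0\le j\le N$, and $\deg y_j\le2^{j+1}$. We use the notation \eqref{eq:weights} and \eqref{eq:b}, and we must show that $\La\lesssim\|x\|_p$. Below, $j$ runs over $0,\dots,N$.

Let $\kappa$ be the least integer with $2^\kappa\ge64\alpha$. By \eqref{eq:deg},
 \begin{equation}\label{eq:gap}
 a_k,\ b_k,\ \beta_{i,k}\ \text{and}\ \gamma_{i,k}\ \text{have degree at most }2^{j-4}\ \text{ if }k\le j-\kappa .
 \end{equation}
Put $x_j^\sharp=\D_j^\sharp x=\sum_{|i-j|\le2}y_i$. Then, by \eqref{eq:lp},
 \begin{equation}\label{eq:xsharp}
 \|(x_j^\sharp)\|_{C_p}\le5\La\quad\text{and}\quad\Big(\sum_j\|x_j^\sharp\|_p^p\Big)^{1/p}\lesssim\|x\|_p .
 \end{equation}
The spectrum of $x-x_j^\sharp$ does not meet $[2^{j-2},2^{j+2}]$. So \eqref{eq:band} shows that
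 \begin{equation}\label{eq:localize}
 \spec\big((x-x_j^\sharp)\,b\big)\cap[5\cdot2^{j-4},\,2^{j+1}]=\emptyset\quad\text{whenever }\deg b\le2^{j-4}.
 \end{equation}
We divide the rest of the proof into three steps.

\medskip\noindent{\it Step 1}. Let $u_j=xa_{j-\kappa}$ and $Q=\sum_j\la\D_ju_j,u_j\ra$. We claim that
 \begin{equation}\label{eq:step1}
 \La^{4\alpha+2}\lesssim\|x\|_p^2\,\La^{4\alpha}+Q .
 \end{equation}
Indeed, $\D_jx=\D_jx_j^\sharp$. By \eqref{eq:gap} and \eqref{eq:localize}, also $\D_j(xb_k)=\D_j(x_j^\sharp b_k)$ for $k\le j-\kappa$. Hence
 $$y_ja_j-\D_ju_j=\sum_{j-\kappa<k\le j}y_jb_k+\sum_{k\le j-\kappa}\big(\D_j(x_j^\sharp)b_k-\D_j(x_j^\sharp b_k)\big).$$
Using H\"older's inequality for the first sum and Lemma~\ref{lem:comm} for the second, we get
 $$\|y_ja_j-\D_ju_j\|_2\lesssim\big(\|y_j\|_p+\|x_j^\sharp\|_p\big)\sum_{k=0}^j2^{-\delta(j-k)}\|b_k\|_r .$$
By \eqref{eq:lp}, \eqref{eq:xsharp} and Lemma~\ref{lem:weights}~iv), the $\ell_2$-norm of the right hand side is $\lesssim\|x\|_p\La^{2\alpha}$. Since $0\le\D_j\le1$ on $L_2(\M)$, we have $\|\D_ju_j\|_2^2\le\la\D_ju_j,u_j\ra$. So \eqref{eq:step1} follows from Lemma~\ref{lem:weights}~v).

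\medskip\noindent{\it Step 2}. We sum $Q$ by parts. Let $v_j=u_j+u_{j-1}=x(a_{j-\kappa}+a_{j-\kappa-1})$. Note that $u_{-1}=0$ and $u_j-u_{j-1}=xb_{j-\kappa}$. Since the $\Phi_j$ are selfadjoint on $L_2(\M)$,
 \begin{equation}\label{eq:abel}
 \begin{split}
 Q&=\la\Phi_Nu_N,u_N\ra-\sum_j\big(\la\Phi_{j-1}u_j,u_j\ra-\la\Phi_{j-1}u_{j-1},u_{j-1}\ra\big)\\
 &=\la\Phi_Nu_N,u_N\ra-\re\sum_j\la\Phi_{j-1}(xb_{j-\kappa}),v_j\ra .
 \end{split}
 \end{equation}
The first term is at most $\|x\|_p^2\|a_{N-\kappa}\|_r^2\le\|x\|_p^2\La^{4\alpha}$. In the last sum we expand $b_{j-\kappa}$ by \eqref{eq:b}. Fix $0\le i<\alpha$ and write
 $$z_j=x\,\beta_{i,j-\kappa},\qquad\gamma_j=\gamma_{i,j-\kappa}.$$
These vanish for $j<\kappa$. By Lemma~\ref{lem:weights}~iii),
 \begin{equation}\label{eq:zgamma}
 \|z\|_{[2i+2]}\lesssim\|x\|_p\La^{2i+1},\qquad\|\gamma\|_{[2\alpha-1-2i]}\lesssim\La^{2\alpha-1-2i}.
 \end{equation}
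We have to estimate
 \begin{equation}\label{eq:split}
 \sum_j\la\Phi_{j-1}(z_j\gamma_j^*),v_j\ra=\sum_j\la\Phi_{j-1}z_j,\,v_j\gamma_j\ra+\sum_j\la w_j,v_j\ra,
 \end{equation}
where
 $$w_j=\Phi_{j-1}(z_j\gamma_j^*)-\Phi_{j-1}(z_j)\,\gamma_j^* .$$
Since $p/(2i+2)>2$, Theorem~\ref{th:vec} and \eqref{eq:zgamma} give
 $$\|(\Phi_{j-1}z_j)\|_{[2i+2]}\lesssim\|x\|_p\La^{2i+1}.$$
On the other hand, $\alpha$ applications of Lemma~\ref{lem:weights}~i), followed by left multiplication by $x$, give
 $$\|(v_j\gamma_j)\|_{[4\alpha-2i]}\lesssim\|x\|_p\,\La^{2\alpha}\,\|\gamma\|_{[2\alpha-1-2i]}\lesssim\|x\|_p\La^{4\alpha-1-2i}.$$
As $(2i+2)+(4\alpha-2i)=p$, we deduce from \eqref{eq:holder} that
 \begin{equation}\label{eq:step2}
 \Big|\sum_j\la\Phi_{j-1}z_j,\,v_j\gamma_j\ra\Big|\lesssim\|x\|_p^2\,\La^{4\alpha}.
 \end{equation}

\medskip\noindent{\it Step 3}. It remains to bound the last sum in \eqref{eq:split}. The exponents $p/(2i+2)$ and $p/(2\alpha-1-2i)$ are greater than $2$, and their reciprocals add up to $1/2$. By Lemma~\ref{lem:local} and H\"older's inequality,
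 $$\|w_j\|_2\lesssim\|z_j\|_{p/(2i+2)}\,\|\gamma_j\|_{p/(2\alpha-1-2i)}.$$
So \eqref{eq:diag} and \eqref{eq:zgamma} imply
 $$\Big(\sum_j\|w_j\|_2^2\Big)^{1/2}\lesssim\|x\|_p\La^{2\alpha}.$$
Next we locate the spectrum of $w_j$. The component of $z_j$ in $H_k$ contributes to the component of $w_j$ in $H_l$ only if
 $$|k-l|\le2^{j-4}\quad\text{and}\quad\f(2^{1-j}k)\ne\f(2^{1-j}l),$$
by \eqref{eq:band} and \eqref{eq:gap}. The function $\f(2^{1-j}\cdot)$ is constant on $[0,2^{j-1}]$ and on $[2^j,\infty)$. Therefore
 $$\spec(w_j)\subset[7\cdot2^{j-4},\,17\cdot2^{j-4}].$$
By \eqref{eq:localize} we may then replace $x$ by $x_j^\sharp$ in $v_j$:
 $$\la w_j,v_j\ra=\big\la w_j,\ x_j^\sharp(a_{j-\kappa}+a_{j-\kappa-1})\big\ra .$$
The Cauchy-Schwarz inequality, Lemma~\ref{lem:weights}~ii) and \eqref{eq:xsharp} now yield
 \begin{equation}\label{eq:step3}
 \sum_j|\la w_j,v_j\ra|\lesssim\|x\|_p\La^{2\alpha}\cdot\La^{2\alpha+1}.
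 \end{equation}

Combining \eqref{eq:step1}, \eqref{eq:abel}, \eqref{eq:split}, \eqref{eq:step2} and \eqref{eq:step3}, we arrive at
 $$\La^{4\alpha+2}\lesssim\|x\|_p^2\,\La^{4\alpha}+\|x\|_p\,\La^{4\alpha+1}.$$
Since $\La$ is finite, this gives $\La\lesssim\|x\|_p$.
\end{proof}

\section{Fourier multipliers}\label{sec:mult}

For $m:[0,\infty)\to\com$ let
 $$\|m\|_{(\sigma)}=|m(0)|+\sup_{j\ge0}\|\psi\,m(2^j\cdot)\|_{\A_\sigma}.$$
We write $\Hol^s=B^s_{\infty,\infty}(\real)$ for the H\"older-Zygmund space of order $s>0$. Here is the main result of the paper.

\begin{thm}\label{th:main}
Let $(G,\ell)$ be of order $\sigma$ with constant $K$, let $\omega$ be any normalized $2$-cocycle on $G$, and let $1<p<\infty$.
\begin{enumerate}[{\rm i)}]
\item If $\|m\|_{(\sigma)}<\infty$, then $m(\ell)$ is completely bounded on $L_p(\LG)$ and
 $$\|m(\ell)\|_{\rm cb}\le C_{p,\sigma,K}\,\|m\|_{(\sigma)}.$$
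This applies if the functions $\psi\,m(2^j\cdot)$, $j\ge0$, are bounded in $H^s(\real)$ for some $s>\sigma+1/2$, or in $B_{2,1}^{\sigma+1/2}(\real)$.
\item If $s>(2\sigma+1)|1/p-1/2|$ and $m\circ\exp\in\Hol^s$, then $m(\ell)$ is completely bounded on $L_p(\LG)$ and
 $$\|m(\ell)\|_{\rm cb}\le C_{p,s,\sigma,K}\big(|m(0)|+\|m\circ\exp\|_{\Hol^s}\big).$$
\end{enumerate}
Both statements hold with $\sigma=1$ for all hyperbolic groups, and with $\sigma=K=1$ for all free groups.
\end{thm}

\begin{proof}
The last sentence is Proposition~\ref{prop:examples}. It suffices to bound $m(\ell)$ on $L_p(\M)$ uniformly in $n$. The term $m(0)\Phi_{-1}$ is covered by Lemma~\ref{lem:local}, so we assume that $m(0)=0$.

i) Let $\|m\|_{(\sigma)}\le1$. Then $|m|\le2$ on $\ent_+$, which settles the case $p=2$. By interpolation and duality we may assume that $p>2$ is an even integer. The functions $f_j=\psi\,m(2^j\cdot)$ are admissible. Let $T_j=f_j(2^{-j}\ell)$. For a polynomial $x$ we have
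 $$m(\ell)x=\sum_{j\ge0}y_j,\qquad y_j=T_jx=T_j\D_j^\sharp x,\qquad\spec(y_j)\subset[2^{j-1},2^{j+1}].$$
By Theorems~\ref{th:vec} and \ref{th:square},
 \begin{equation}\label{eq:yRC}
 \max\big\{\|y\|_{C_p},\,\|y\|_{R_p}\big\}\lesssim\|x\|_p .
 \end{equation}
Let $L$ be the least integer with $2^L\ge4p$. Consider distinct indices $j_1,\dots,j_p$ in one residue class modulo $L$, and let $j$ be the largest of them. By cyclicity of the trace, $\tau(y_{j_1}^*y_{j_2}\cdots y_{j_{p-1}}^*y_{j_p})$ is of the form $\tau(y_jw)$ or $\tau(y_j^*w)$ with
 $$\deg w\le(p-1)2^{j-L+1}<2^{j-1}.$$
So it vanishes. Thus Theorem~\ref{th:pisier} applies to each of the $L$ residue classes, and \eqref{eq:yRC} gives $\|m(\ell)x\|_p\lesssim\|x\|_p$.

ii) This is an interpolation argument in the manner of Calder\'on and Torchinsky \cite{CT}. We may assume that $p>2$ and $\|m\circ\exp\|_{\Hol^s}\le1$. Write $m\circ\exp=\sum_{k\ge0}\mu_k$, where the Fourier transform of $\mu_k$ is supported in $[-2^{k+1},2^{k+1}]$ and $\|\mu_k\|_\infty\lesssim2^{-ks}$. Let $m_k(t)=\mu_k(\log t)$ for $t>0$ and $m_k(0)=0$. By Bernstein's inequality,
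 $$\sup_j\|\psi\,m_k(2^j\cdot)\|_{H^{s_0}}\lesssim2^{k(s_0-s)}$$
for every integer $s_0\ge0$, and then for every real $s_0\ge0$ by interpolation. Take $s_0>\sigma+1/2$ and $p<p_0<\infty$. By i), $m_k(\ell)$ has norm $\lesssim2^{k(s_0-s)}$ on $L_{p_0}(\M)$. On $L_2(\M)$ it has norm $\lesssim2^{-ks}$. Hence its norm on $L_p(\M)$ is
 $$\lesssim2^{k(\vartheta s_0-s)},\qquad\vartheta=\frac{1/2-1/p}{1/2-1/p_0}.$$
As $s_0\to\sigma+1/2$ and $p_0\to\infty$, the number $\vartheta s_0$ tends to $(2\sigma+1)(1/2-1/p)<s$. So we can choose $s_0$ and $p_0$ such that these norms are summable over $k$.
\end{proof}

We deduce the two-sided Littlewood-Paley inequality. Let $(\e_j)$ be independent random signs.

\begin{cor}\label{cor:LP}
Let $(G,\ell)$ be of order $\sigma$ and $1<p<\infty$. For every polynomial $x$,
 $$\|x\|_p\approx\|\Phi_{-1}x\|_p+\mathbb E\Big\|\sum_{j\ge0}\e_j\D_jx\Big\|_p .$$
The last term is equivalent to $\max\{\|(\D_jx)\|_{C_p},\|(\D_jx)\|_{R_p}\}$ if $p\ge2$. If $p<2$, it is equivalent to the infimum of $\|y\|_{C_p}+\|z\|_{R_p}$ over all decompositions $\D_jx=y_j+z_j$.
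\end{cor}

\begin{proof}
The symbols of $\sum_{j\ge0}\e_j\D_j$ and $\sum_{j\ge0}\e_j\D_j^\sharp$ have $\|\cdot\|_{(\sigma)}$-norms bounded independently of the signs. The first assertion then follows from Theorem~\ref{th:main}~i), Lemma~\ref{lem:local} and the identity
 $$x-\Phi_{-1}x=\mathbb E\Big[\Big(\sum_{j\ge0}\e_j\D_j^\sharp\Big)\Big(\sum_{k\ge0}\e_k\D_kx\Big)\Big].$$
The rest is the noncommutative Khintchine inequality \cite{LP}.
\end{proof}

\begin{rk}
Let $G$ be hyperbolic. Theorem~\ref{th:main}~ii) shows that the imaginary powers $\ell^{{\rm i}u}$, $u\in\real$, defined as $0$ on $H_0$, satisfy
 $$\|\ell^{{\rm i}u}\|_{{\rm cb}(L_p)}\le C\,(1+|u|)^s\quad\text{for every } s>3\,\Big|\frac1p-\frac12\Big| .$$
By part i) and Cauchy's estimates, $\ell$ has a completely bounded $H_\infty$-functional calculus on $L_p$ on sectors of arbitrarily small angle.
\end{rk}

\begin{rk}
The group enters our proofs only through the grading of the polynomials, the relations \eqref{eq:band} and \eqref{eq:sym}, and the complete bound on $e^{-z\ell}$ at $p=\infty$. So Theorem~\ref{th:main} holds for any finite von Neumann algebra with a dense $*$-subalgebra graded in this way.
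\end{rk}

\section{Optimality on free groups}\label{sec:sharp}

We now show that the indices in Theorem~\ref{th:main} are the right ones for free groups. As in the work of Bo\.zejko and Fendler \cite{BF} on partial sums, it is enough to test on radial elements.

\begin{thm}\label{th:sharp}
Let $2\le\nu<\infty$, $1<p<\infty$ and $0<s<3|1/p-1/2|$. There is a function $m$ with $m\circ\exp\in\Hol^s$ such that $m(\ell)$ is unbounded on $L_p(\mathcal L(\F_\nu))$. Consequently, for no $s<3/2$ does the condition $\sup_j\|\psi\,m(2^j\cdot)\|_{H^s}<\infty$ imply boundedness on $L_p$ for all $1<p<\infty$.
\end{thm}

\begin{proof}
The second assertion follows from the first, because $\Hol^{s'}$ embeds locally into $H^s$ for $s'>s$. To prove the first, we may assume that $p<2$, by duality. Suppose that there is no such $m$. By the closed graph theorem,
 \begin{equation}\label{eq:closed}
 \|m(\ell)\|_{L_p\to L_p}\le C\,\|m\circ\exp\|_{\Hol^s}\quad\text{whenever } m(0)=0 .
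 \end{equation}

We recall the structure of the radial subalgebra (see \cite{FP}). Let $h=2\nu-1$, $\chi_k=\sum_{\ell(g)=k}\lambda(g)$ and $e_k=\chi_k/\|\chi_k\|_2$. The von Neumann algebra generated by $\chi_1$ is isomorphic, with its trace, to $L_\infty([0,\pi],\mu)$, where $\mu$ is a probability measure with density comparable to $\sin^2\theta$. The $e_k$ form an orthonormal basis of $L_2(\mu)$, with $e_0=1$ and
 $$e_k(\theta)=\sqrt{\frac h{h+1}}\ \frac{\sin(k+1)\theta-h^{-1}\sin(k-1)\theta}{\sin\theta},\qquad k\ge1 .$$
Thus $|e_k(\theta)|\le2\min\{k+1,1/\sin\theta\}$ and $e_k(0)\gtrsim k$. It follows that $\|e_k\|_{5/2}\lesssim1$. As $1=\|e_k\|_2\le\|e_k\|_1^{1/6}\|e_k\|_{5/2}^{5/6}$, we get $\|e_k\|_1\gtrsim1$.

For an integer $N\ge1$ let
 $$x_N=\sum_{k\ge0}\f\Big(\frac k{2N}\Big)\,e_k(0)\,e_k .$$
Clearly $\|x_N\|_\infty\lesssim N^3$. If $(u_l)$ are bounded probability densities with respect to $\mu$ whose supports shrink to $\theta=0$, then $\f(\ell/2N)u_l\to x_N$ uniformly. So $\|x_N\|_1\lesssim1$ by Lemma~\ref{lem:local}. Therefore
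 $$\|x_N\|_p\lesssim N^{3(1-1/p)}.$$
Let $\phi$ be a smooth function supported in $[-1/2,1/2]$ with $\phi(0)=1$, and put
 $$m_\e(t)=\sum_{k=N}^{2N}\e_k\,\phi(t-k).$$
For each $l\ge0$, the derivative of order $l$ of $m_\e\circ\exp$ is $O(N^l)$. Hence $\|m_\e\circ\exp\|_{\Hol^s}\lesssim N^s$. By the inequalities of Khintchine and Minkowski,
 $$\mathbb E\|m_\e(\ell)x_N\|_p\ge\mathbb E\Big\|\sum_{k=N}^{2N}\e_k\,e_k(0)\,e_k\Big\|_1
 \gtrsim\Big(\sum_{k=N}^{2N}e_k(0)^2\|e_k\|_1^2\Big)^{1/2}\gtrsim N^{3/2}.$$
So \eqref{eq:closed} gives $N^{3/2}\lesssim N^{s+3(1-1/p)}$ for all $N$. This forces $s\ge3(1/p-1/2)$, a contradiction.
\end{proof}

Our method gives no information at $p=1$, which leaves the following question.

\begin{problem}
Let $G$ be a hyperbolic group and $\sup_{j\ge0}\|\psi\,m(2^j\cdot)\|_{H^s}<\infty$ for some $s>3/2$. Is $m(\ell)$ of weak type $(1,1)$ on $\mathcal L(G)$?
\end{problem}

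\end{document}
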